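\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}

\title[Partial Regularity for the Scalar Curvature Equation]
{Partial Regularity of Stable Solutions for the Scalar Curvature Equation in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $M^n\subset\R^{n+1}$, $n\geq3$, be a stable embedded $2$-convex hypersurface with
\[\sigma_2(\kappa)=f>0,\]
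where $f$ is Lipschitz. We do not assume that $M$ is a graph or that it is semi-convex. We prove an $\varepsilon$-regularity theorem and a compactness theorem in every dimension: under an $L^{1+\alpha}$ bound for the mean curvature, the curvature of a subsequence stays bounded away from a closed set of dimension at most $n-5-4/\sqrt n$. As an application, we construct hypersurfaces of prescribed scalar curvature between two barriers, closed or with boundary on a convex hypersurface, whose singular set has codimension greater than five. The main tools are a trace--Jacobi inequality, a Sobolev inequality for the Newton tensor, and a De Giorgi iteration for the tilt.
\end{abstract}
\maketitle

\section{Introduction}

For an oriented hypersurface $M\subset\R^{n+1}$, let $\nu$ be the unit normal, $A=d\nu$ the shape operator, $\kappa=(\kappa_1,\dots,\kappa_n)$ its eigenvalues and $H=\tr A$. We consider the scalar curvature equation
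\begin{equation}\label{eq:main}
 \sigma_2(\kappa)=f>0,\qquad
 \kappa\in\Gamma_2=\{\sigma_1>0,\ \sigma_2>0\}.
\end{equation}
Its linearization under normal variations is $-(L+V)$, where
\[
 F=HI-A>0,\qquad Lv=\Div_M(F\nabla v),\qquad V=\tr(FA^2).
\]
We write $|v|_F^2=F(v,v)$. For an open set $U\subset\R^{n+1}$ and $\Lambda\geq1$, let $\cS(U,\Lambda)$ be the class of smooth, properly embedded hypersurfaces of $U$ that satisfy \eqref{eq:main} with
\[
 \Lambda^{-1}\leq f\leq\Lambda,\qquad |\nabla f|\leq\Lambda,
\]
and are \emph{stable} in the sense that
\begin{equation}\label{eq:stable}
 \int_MV\xi^2\leq\int_M\bigl(|\nabla\xi|_F^2+\Lambda H\xi^2\bigr)
\end{equation}
for all compactly supported Lipschitz $\xi$. For suitable $\Lambda$, this includes the $2$-convex critical points of $\frac12\int_{\partial E}H-\int_Ef$ with nonnegative second variation; see \cite{ACC} for this variational structure.

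We prove the following compactness theorem.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $M_j\in\cS(U,\Lambda)$. Assume one of the following.
\begin{enumerate}
\item[(a)] For some $\alpha>0$, $\sup_j\int_{M_j\cap U'}H^{1+\alpha}<\infty$ for every $U'\Subset U$.
\item[(b)] The set $\R^{n+1}\setminus U$ is compact and convex (possibly empty), and the $M_j$ lie in a fixed ball and have bounded area.
\end{enumerate}
Then there are a subsequence and a relatively closed set $S\subset U$ with
\[
 \dim_{\mathcal H}S\leq n-5-\frac4{\sqrt n},
 \qquad S=\emptyset\ \text{ if }n\leq6,
\]
such that the curvatures of the $M_j$ are uniformly bounded on each compact subset of $U\setminus S$.
\end{theorem}

One cannot take $\alpha=0$ in (a). The rotational surfaces of Gauss curvature $1$ with profile radius $a\cos s$, multiplied by $\R^{n-2}$, have $V=H$ and locally bounded $\int H$. They collapse onto part of an $(n-1)$-plane as $a\to0$.

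Behind Theorem~\ref{thm:main} is an interior curvature estimate in which the gradient bound is a conclusion.

\begin{theorem}\label{thm:eps}
For $n\geq3$ and $\Theta>0$ there are $\varepsilon,\theta\in(0,1)$ with the following property. Let $M\in\cS(B_{2r},\Lambda)$ with $r\leq1/\Lambda$, and suppose that
\[
 |M|\leq\Theta r^n,\qquad \int_MH\leq\varepsilon r^{n-1}.
\]
Then $|\langle\nu,e\rangle|\geq\sqrt3/2$ on $M\cap B_{\theta r}$ for some fixed unit vector $e$, and
\[
 \sup_{M\cap B_{\theta r/2}}|A|\leq C(n,\Lambda,\theta r)
 \Bigl(\int_{M\cap B_{\theta r}}H^3\Bigr)^{1/2}.
\]
\end{theorem}

These estimates lead to an existence theorem that has no stability hypothesis. Curvatures of boundaries are taken with respect to the outer normal.

\begin{theorem}\label{thm:exist}
Let $n\geq3$, let $\Omega\subset\R^{n+1}$ be a smooth bounded domain, and let $f>0$ be Lipschitz on $\overline\Omega$. Let $\Omega_0$ be a smooth open set with $\Omega_0\cap\Omega\neq\emptyset$ and $\partial\Omega\not\subset\overline\Omega_0$, and put $\Sigma=\partial\Omega\cap\partial\Omega_0$. Assume that
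\begin{enumerate}
\item[(i)] $\kappa\in\Gamma_2$ and $\sigma_2(\kappa)>f$ on $\partial\Omega$;
\item[(ii)] at each point of $\partial\Omega_0\cap\Omega$, either $\kappa\notin\Gamma_2$ or $\sigma_2(\kappa)<f$;
\item[(iii)] either $\overline\Omega_0\subset\Omega$, or $\Omega_0$ is convex.
\end{enumerate}
Then there is an open set $E$ with $\Omega\cap\overline\Omega_0\subset E\subset\Omega$ and $\overline E\cap\partial\Omega\subset\overline\Omega_0$, such that $M=\partial E\cap\Omega$ is nonempty and $\overline M\setminus M\subset\Sigma$. Outside a relatively closed set $S$ with
\[
 \dim_{\mathcal H}S\leq n-5-\frac4{\sqrt{n+1}},
 \qquad S=\emptyset\ \text{ if }n\leq6,
\]
the set $M$ is an embedded $C^2$ hypersurface that solves \eqref{eq:main}. It is smooth there if $f$ is smooth.
\end{theorem}

In the first case of (iii), $M$ is closed. In the second, $M$ solves a Plateau problem for $\Sigma$, and $f$ may be constant. No regularity along $\Sigma$ is asserted.

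Interior estimates for $\sigma_2$ go back to Heinz \cite{Heinz} in dimension two. For the Hessian equation $\sigma_2(D^2u)=1$ they were proved by Warren--Yuan \cite{WY} in dimension three, by Shankar--Yuan \cite{SY} in dimension four, and by Li--Wu \cite{LW} in every dimension. Chen--Zhou--Zhu \cite{CZZ} treated H\"older right-hand sides, and Hung--Liu--Trudinger \cite{HLT} treated Dini ones.

For the curvature equation, Guan--Qiu \cite{GQ} and Chen--Jian--Zhou \cite{CJZ} obtained estimates for convex graphs. Qiu \cite{Qiu} and Fan--Shankar \cite{FS} treated dimensions three and four. Qiu--Yan \cite{QY} settled the case of constant $f$ in all dimensions, and Liang \cite{Liang} the case of semi-convex graphs with Lipschitz $f$. Each of these results concerns a graph with bounded gradient.

The existence theory has a similar restriction. Caffarelli--Nirenberg--Spruck \cite{CNS} construct closed solutions as radial graphs. They require concentric spheres as barriers, and the condition $\partial_\rho(\rho^2f)\leq0$, where $\rho=|X|$, which supplies the gradient bound. Gerhardt \cite{Gerhardt} and Guan--Spruck \cite{GS} work with locally convex hypersurfaces and with curvature functions that exclude $\sigma_2$ when $n\geq3$. For the mean curvature such restrictions are unnecessary, because stable solutions have a regularity theory, due to Schoen--Simon--Yau \cite{SSY} and Schoen--Simon \cite{SS}. This suggests a question.

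\medskip
\noindent\textbf{Question.}
Does the scalar curvature equation have a regularity theory in all dimensions for hypersurfaces that are neither graphs nor convex?
\medskip

Theorems~\ref{thm:main}--\ref{thm:exist} give such a theory for stable solutions. We do not know whether the dimension bounds are optimal, and they leave the case $n=7$ undecided. A mean convex scalar-flat cone over a product of spheres has $V=(n-2)H/|X|^2$, and by Hardy's inequality it is stable exactly when $n\geq8$. So the natural guess is $n-8$.

Two tools of minimal surface theory are missing here. The operator $L$ is not uniformly elliptic, and we know of no monotonicity formula that produces tangent cones. The proof avoids both in three steps.

First, we estimate $\int VH^p$ by the method of \cite{SSY}. Liang \cite{Liang} observed that the gradient coefficient in the Jacobi inequality for $H$ can fall below $1$. We show from the quadratic form in that paper that the coefficient can be taken arbitrarily close to $4/n$ on all of $\Gamma_2$. Under \eqref{eq:stable} this is enough.

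Second, we apply Serre's determinant inequality \cite{Serre} to the tensor $F+I$. The result is a Sobolev inequality for the measure $(1+H)\,d\mu$, where $\mu$ is the area. Its constant does not depend on $\inf f$, so it survives blow-up. With it we run a De Giorgi iteration for the tilt, following the idea of Bellettini's proof \cite{Bellettini} of the Schoen--Simon sheeting theorem.

Third, a Hardy inequality for $F$ shows that the hypotheses of Theorem~\ref{thm:eps} hold at small scales, except where the measure estimated in the first step has large density. This replaces dimension reduction.

Theorem~\ref{thm:exist} is obtained by blowing up graphs in one more dimension. This device comes from the work of Schoen--Yau \cite{SchoenYau} and Eichmair \cite{Eichmair} on Jang's equation.

Sections~\ref{sec:spectral} and~\ref{sec:form} contain the algebra. The integral estimates are derived in Sections~\ref{sec:jacobi} and~\ref{sec:sobolev}. Theorems~\ref{thm:eps}, \ref{thm:main} and~\ref{thm:exist} are proved in Sections~\ref{sec:tilt}, \ref{sec:density} and~\ref{sec:exist}, respectively.

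\section{Spectral structure without semi-convexity}\label{sec:spectral}

Throughout, $n\geq3$, $\kappa\in\Gamma_2$, $\kappa_1\geq\dots\geq\kappa_n$ and $\kappa_-=\max\{-\kappa_n,0\}$. The eigenvalues of $F$ are $\ell_i=H-\kappa_i$, so $V=\sum_i\ell_i\kappa_i^2$. Since $H^2=|A|^2+2f$, we have $|A|<H$ and $H\geq\sqrt{2f}$.

\begin{lemma}\label{lem:spectral}
We have
\begin{equation}\label{eq:ell}
 \frac fH\leq\ell_i<\frac{2(n-1)}nH\quad(i\geq1),\qquad
 \ell_i\geq\frac H{2n^2}\quad(i\geq2),\qquad V\geq H\kappa_-^2.
\end{equation}
Moreover, there is $\gamma_0=\gamma_0(n)\in(0,1)$ such that
\begin{equation}\label{eq:spread}
 V-\max_i\ell_i\kappa_i^2\geq\gamma_0(V-fH).
\end{equation}
\end{lemma}

\begin{proof}
Expanding $\sigma_2$, as in \cite[Lemma 2.1]{Liang}, gives
\begin{equation}\label{eq:ellH}
 \ell_iH=f+\frac12\Bigl(\ell_i^2+\sum_{j\neq i}\kappa_j^2\Bigr).
\end{equation}
Together with $\kappa_1\geq H/n$, this gives both lower bounds for $\ell_i$. The upper bound follows from $(H-\ell_i)^2+\ell_i^2/(n-1)\leq|A|^2<H^2$. If $\kappa_n<0$, then $\ell_n>H$, so $V\geq H\kappa_-^2$.

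By \eqref{eq:ellH}, each of $\ell_1\kappa_1^2$ and $\ell_2\kappa_2^2$ is at least $H\kappa_2^2/(2n^2)$. Hence so is the left side of \eqref{eq:spread}. Next, $\ell_1=\kappa_2+\dots+\kappa_n>0$ implies $\ell_1\leq n\kappa_2$ and $|\kappa_i|\leq n\kappa_2$ for $i\geq2$. Using \eqref{eq:ellH} again,
\[
 V\leq\ell_1H^2+CH\kappa_2^2\leq fH+CH\kappa_2^2.
\]
This proves \eqref{eq:spread}.
\end{proof}

We will use without comment that, for tangent vectors $v$,
\[
 \frac fH|v|^2\leq|v|_F^2\leq2H|v|^2 ,
\]
and that $H$ has a positive lower bound on $\cS(U,\Lambda)$.

\section{The unshifted quadratic form}\label{sec:form}

\begin{lemma}\label{lem:form}
Fix $k$ and put $t=\ell_k/H$. Suppose that either $0\leq\delta<4/n$, or $\delta=7/6$ and $t\leq5/4$. Then for all $z\in\R^n$,
\[
 z_k^2+3\sum_{i\neq k}z_i^2\geq(1+\delta t)\Bigl(\sum_iz_i\Bigr)^2
 -\frac{C(n,\delta)}f\Bigl(\sum_i\ell_iz_i\Bigr)^2 .
\]
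\end{lemma}

\begin{proof}
Write the left side as $\|z\|^2=z\cdot D_kz$ with $D_k$ diagonal, and let $\mathbf 1=(1,\dots,1)$. Then $\mathbf 1\cdot D_k^{-1}\mathbf 1=(n+2)/3$, and
\[
 b:=\mathbf 1\cdot D_k^{-1}\ell=\frac{(n-1+2t)H}3,\qquad
 c:=\ell\cdot D_k^{-1}\ell=\frac{(n-1+2t^2)H^2-2f}3\geq\frac{H^2}3.
\]
By orthogonal projection, as in \cite[Lemma 3.1]{Liang}, every $z'$ with $\ell\cdot z'=0$ satisfies $(\mathbf 1\cdot z')^2\leq R\|z'\|^2$, where $R=(n+2)/3-b^2/c$. Dropping the term $-2f$ from $c$ increases $R$, and gives
\[
 R\leq\frac1{1+tP(t)/Q(t)},\qquad
 \begin{aligned}
 P(t)&=4(n-1)-2(n-3)t,\\
 Q(t)&=3(n-1)-4(n-1)t+2nt^2>0.
 \end{aligned}
\]
The concave function $nP-4Q$ equals $4(n-1)(n-3)$ at $t=0$ and vanishes at $t=2(n-1)/n$. So $P/Q\geq4/n$ in the range allowed by \eqref{eq:ell}. Also $3P-4Q=t(10n+2-8nt)$, so $P/Q\geq4/3$ for $t\leq5/4$. In both cases of the lemma, therefore, $P/Q\geq\delta+\sigma$ with $\sigma=\sigma(n,\delta)>0$.

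For general $z$, write $z=z'+c^{-1}(\ell\cdot z)D_k^{-1}\ell$. Then $\ell\cdot z'=0$ and $\|z'\|\leq\|z\|$. Since $b/c\leq C/H$, Young's inequality gives
\[
 (\mathbf 1\cdot z)^2\leq\Bigl(1+\frac{\sigma t}4\Bigr)R\|z\|^2+\frac{C(\ell\cdot z)^2}{tH^2}.
\]
Multiply by $1+\delta t$, which is less than $4$. The lemma follows because $(1+\delta t)(1+\sigma t/4)R\leq1$ and $tH^2\geq f$.
\end{proof}

\section{The trace--Jacobi inequality and stability}\label{sec:jacobi}

Let $X$ be the position vector and $X^T$ its tangential part. The Codazzi equations give $\Div_MF=0$. We use the standard identities
\begin{gather}
 LX=-2f\nu,\qquad L\nu+V\nu=\nabla f,\qquad
 \Div_M(FX^T)=(n-1)H-2f\langle X,\nu\rangle,\label{eq:basic}\\
 LH+VH=\Delta_Mf+|\nabla A|^2-|\nabla H|^2+2f|A|^2.\label{eq:simons}
\end{gather}
A derivation of \eqref{eq:simons} is in \cite[Section 4]{Liang}. In this section $M\in\cS(U,\Lambda)$, and constants may depend on $n$ and $\Lambda$.

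\begin{proposition}[Trace--Jacobi inequality]\label{prop:jacobi}
Let $\delta$ be either a constant in $[0,4/n)$, or the function equal to $7/6$ where $\kappa_-\leq H/4$ and to $1/n$ elsewhere. Then
\begin{equation}\label{eq:jacobi}
 LH+VH\geq\delta\frac{|\nabla H|_F^2}H+\Delta_Mf-C_\delta .
\end{equation}
\end{proposition}

\begin{proof}
In a principal frame, the symmetry of $h_{ijk}$ gives
\[
 |\nabla A|^2\geq\sum_k\Bigl(h_{kkk}^2+3\sum_{i\neq k}h_{iik}^2\Bigr).
\]
Apply Lemma~\ref{lem:form} to $z_i=h_{iik}$, for which $\sum_iz_i=H_k$ and $\sum_i\ell_iz_i=f_k$. Sum over $k$ and insert the result in \eqref{eq:simons}.
\end{proof}

Let $q\geq1$, and let $\zeta\geq0$ be a compactly supported Lipschitz function on $M$. On $\{\zeta>0\}$ put
\[
 a=\frac{\nabla H}H,\qquad z=\frac{\nabla\zeta}\zeta,\qquad
 \cI[v]=\int_{\{\zeta>0\}}v\,H^{2q}\zeta^2 .
\]
Multiply \eqref{eq:jacobi} by $H^{2q-1}\zeta^2$ and integrate by parts. The term containing $\Delta_Mf$ is bounded by $C\cI[H^{-1/2}(|a|_F+|z|_F)]$. Hence, for every $\epsilon\in(0,1)$,
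\[
 \cI[V]\geq\cI\bigl[(2q-1+\delta-\epsilon)|a|_F^2+2F(a,z)-\epsilon|z|_F^2\bigr]-C\cI[H].
\]
On the other hand, \eqref{eq:stable} with $\xi=H^q\zeta$ reads $\cI[V]\leq\cI[|qa+z|_F^2+\Lambda H]$. Multiplying this by $1+\epsilon$ and subtracting, we obtain
\begin{multline}\label{eq:master}
 \cI\bigl[\epsilon V+(2q-1+\delta-\epsilon)|a|_F^2+2F(a,z)\\
 -(1+\epsilon)|qa+z|_F^2-\epsilon|z|_F^2\bigr]\leq C_0\,\cI[H],
\end{multline}
where $C_0$ does not depend on $\zeta$.

\begin{proposition}[Energy inequality]\label{prop:energy}
For $2\leq p<2+4/\sqrt n$,
\[
 \int_M\bigl(H^{p-2}|\nabla H|_F^2+VH^p\bigr)\zeta^2
 \leq C_p\int_MH^{p+1}\bigl(\zeta^2+|\nabla\zeta|^2\bigr).
\]
\end{proposition}

\begin{proof}
Take $q=p/2$ and a constant $\delta$ with $(q-1)^2<\delta<4/n$. The coefficient of $|a|_F^2$ in \eqref{eq:master} is $\delta-(q-1)^2-\epsilon(1+q^2)$, which is positive for small $\epsilon$. Absorb the mixed terms by Young's inequality.
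\end{proof}

With a convex weight, the curvature can be removed from the right side. This is an integral form of Pogorelov's argument; compare \cite{SUW}.

\begin{proposition}[Weighted estimate]\label{prop:weighted}
Let $\eta\in C^\infty(\R^{n+1})$. Suppose that $M\cap\{\eta\geq0\}$ is compact and that $\sum_i\ell_iD^2\eta(e_i,e_i)\geq H$ on $M$, where $e_i$ is a principal frame. Then
\[
 \int_MH^3\eta_+^{2\beta}\leq C\,|M\cap\{\eta>0\}|,
\]
where $\beta$ and $C$ depend only on $n$, $\Lambda$ and an upper bound for $\eta+|D\eta|$ on $M\cap\{\eta\geq0\}$.
\end{proposition}

\begin{proof}
In \eqref{eq:master} take $q=1$, the nonconstant $\delta$ of Proposition~\ref{prop:jacobi}, $\epsilon=1/(100n)$, and $\zeta=\eta_+^\beta$ with $\beta\geq100$. This gives
\[
 \cI\bigl[\epsilon V+(\delta-3\epsilon)|a|_F^2-(1+3\epsilon)|z|_F^2\bigr]\leq C_0\cI[H].
\]
The divergence theorem for $H^2\zeta F\nabla\zeta$ gives
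\[
 \cI\bigl[2F(a,z)+(2-\beta^{-1})|z|_F^2+\beta L\eta/\eta\bigr]=0.
\]
Add the two relations. The resulting quadratic form
\[
 (\delta-3\epsilon)|a|_F^2+2F(a,z)+(1-3\epsilon-\beta^{-1})|z|_F^2
\]
is nonnegative where $\delta=7/6$. On the remaining set $Z=\{\kappa_->H/4\}$ it is at least $-2n|z|_F^2\geq-C\beta^2H/\eta^2$, while $V\geq H^3/16$ there. By \eqref{eq:basic}, $L\eta\geq H-C$. Thus $\cI[J]\leq0$, where
\[
 J=\mathbf 1_Z\Bigl(\frac{\epsilon H^3}{16}-\frac{C\beta^2H}{\eta^2}\Bigr)
 +\frac{\beta(H-C)}\eta-C_0H .
\]
Fix $\beta\geq2(C_0+1)\sup_M\eta$. For a sufficiently large constant $K$, we have $J\geq H$ where $H\eta\geq K$. Where $H\eta<K$, we have $J\geq H-C\eta^{-3}$, and $H^2\eta^{2\beta-3}$ is bounded. Hence $\cI[H]\leq C|M\cap\{\eta>0\}|$.
\end{proof}

\section{A Sobolev inequality for the Newton tensor}\label{sec:sobolev}

Put $\chi=n/(n-1)$. We use the following theorem of Serre \cite[Theorem 2.3]{Serre}: if $\mathbf S$ is a smooth, compactly supported field of symmetric positive semidefinite matrices on $\R^n$, then
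\begin{equation}\label{eq:serre}
 \int_{\R^n}(\det\mathbf S)^{\frac1{n-1}}\leq C(n)\|\Div\mathbf S\|_{L^1}^{\chi}.
\end{equation}

\begin{proposition}\label{prop:sobolev}
Let $M$ satisfy \eqref{eq:main} with $f\leq\Lambda$. For every compactly supported Lipschitz function $\psi\geq0$ on $M$,
\begin{equation}\label{eq:sobolev}
 \Bigl(\int_M(1+H)\psi^\chi\Bigr)^{1/\chi}
 \leq C(n,\Lambda)\int_M\bigl(\sqrt H|\nabla\psi|_F+|\nabla\psi|+(1+H)\psi\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Denote the integral on the right by $T$, and let $G=F+I$. By \eqref{eq:ell} and \eqref{eq:basic},
\[
 \det G\geq c(n)(1+H)^{n-1},\qquad \Div_M(G\nabla x_a)=-(2f+H)\nu_a
\]
for each ambient coordinate $x_a$. Fix $k$, and let $\pi:M\to\R^n$ be the projection that omits $x_k$. Its Jacobian is $|\nu_k|$. Define a positive semidefinite matrix of measures on $\R^n$ by
\[
 \mathbf S^{ab}=\pi_\#\bigl(\psi\,G(\nabla x_a,\nabla x_b)\,d\mu\bigr),\qquad a,b\neq k .
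\]
For $\phi\in C_c^\infty(\R^n)$,
\begin{align*}
 \sum_b\int\partial_b\phi\,d\mathbf S^{ab}
 &=\int_M\psi\,G\bigl(\nabla x_a,\nabla(\phi\circ\pi)\bigr)\\
 &=\int_M(\phi\circ\pi)\bigl((2f+H)\nu_a\psi-G(\nabla x_a,\nabla\psi)\bigr).
\end{align*}
So $\Div\mathbf S$ is a measure of mass at most $CT$.

By the area formula, the absolutely continuous part of $\mathbf S$ has density
\[
 \mathbf S_0(y)=\sum_{\pi(X)=y,\ \nu_k(X)\neq0}\psi\,|\nu_k|^{-1}\,d\pi\,G\,d\pi^T .
\]
Each summand has determinant $\psi^n|\nu_k|^{2-n}\det G$. By Minkowski's determinant inequality, $\det^{1/(n-1)}$ is superadditive on positive semidefinite matrices. Apply \eqref{eq:serre} to mollifications of $\mathbf S$, which converge to $\mathbf S_0$ almost everywhere. The area formula and Fatou's lemma give
\[
 \int_M\psi^\chi\bigl(|\nu_k|\det G\bigr)^{\frac1{n-1}}
 \leq\int_{\R^n}(\det\mathbf S_0)^{\frac1{n-1}}\leq CT^\chi .
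\]
Sum over $k$ and use $\sum_k|\nu_k|^{1/(n-1)}\geq1$.
\end{proof}

If $M\in\cS(U,\Lambda)$, then $|\nabla w|\leq\sqrt{\Lambda H}|\nabla w|_F$ and $1\leq CH$. So \eqref{eq:sobolev} with $\psi=w^2$ gives
\begin{equation}\label{eq:sobolev2}
 \Bigl(\int_MH|w|^{2\chi}\Bigr)^{1/\chi}\leq C\int_M\bigl(|\nabla w|_F^2+Hw^2\bigr).
\end{equation}

\begin{proposition}[Local energy bound]\label{prop:local}
Let $M\in\cS(B_{2R},\Lambda)$, $0<\alpha\leq1$ and $2\leq p<2+4/\sqrt n$. Then
\[
 \int_{M\cap B_{R/2}}\bigl(H^{p-2}|\nabla H|_F^2+VH^p+H^{p+1}\bigr)\leq C,
\]
where $C$ depends only on $n,\Lambda,R,\alpha,p$ and an upper bound for $\int_MH^{1+\alpha}$.
\end{proposition}

\begin{proof}
Let $\|\cdot\|_{s,r}$ be the $L^s$ (quasi)norm on $M\cap B_r$ for the measure $H\,d\mu$. Let $R\leq r<r'\leq3R/2$. Proposition~\ref{prop:energy} and \eqref{eq:sobolev2}, with $w=H^{p/2}\zeta$, give the first inequality in
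\[
 \|H\|_{p\chi,r}\leq C(r'-r)^{-2/p}\|H\|_{p,r'}
 \leq\frac12\|H\|_{p\chi,r'}+C(r'-r)^{-C}\|H\|_{\alpha,2R}.
\]
The second follows by interpolation and Young's inequality. The usual iteration over radii \cite[Lemma 4.3]{HL} gives $\|H\|_{p\chi,R}\leq C\|H\|_{\alpha,2R}$. This bounds $\int_{M\cap B_R}H^{p+1}$, and Proposition~\ref{prop:energy} bounds the other two terms.
\end{proof}

\section{The tilt estimate and \texorpdfstring{$\varepsilon$}{epsilon}-regularity}\label{sec:tilt}

The lower bound for $f$ is lost under magnification, so we introduce a second class. Let $\cS_0$ consist of the smooth, properly embedded hypersurfaces of $B_2$ that satisfy \eqref{eq:main} with $f\leq1$ and $|\nabla f|\leq1$, and satisfy \eqref{eq:stable} with $\Lambda=1$. This class is preserved by magnification followed by restriction to $B_2$. If $M\in\cS(B_{2r},\Lambda)$ and $r\leq1/\Lambda$, then $r^{-1}M\in\cS_0$.

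For a unit vector $e$, set
\[
 \varphi=\langle\nu,e\rangle,\qquad g=\sqrt{1-\varphi^2}=|e^T|,\qquad \tau=\gamma_0/4 .
\]

\begin{lemma}[Tilt estimate]\label{lem:tilt}
There is $\varepsilon_1(n)>0$ such that, if $M\in\cS_0$ and
\[
 \int_{M\cap\{g>\tau\}}(1+H)\leq\varepsilon_1,
\]
then $g\leq2\tau$ on $M\cap B_1$.
\end{lemma}

\begin{proof}
Since $\nabla\varphi=Ae^T$, we have $|\nabla\varphi|_F^2\leq g^2\max_i\ell_i\kappa_i^2$. Where $g>0$, we have $|\nabla g|_F^2\leq V$ and $|\nabla g|\leq H$. There \eqref{eq:basic} and \eqref{eq:spread} give
\[
 g(Lg+Vg)=V-\frac{|\nabla\varphi|_F^2}{g^2}-\varphi\langle\nabla f,e^T\rangle
 \geq\gamma_0(V-H)-g .
\]
Let $k\in[\tau,2\tau]$. As $k\leq\gamma_0/2$, it follows that
\[
 L(g-k)+V(g-k)\geq\frac{\gamma_0}2V-4(1+H)\qquad\text{on }\{g>k\}.
\]
Multiply by $(g-k)_+\zeta^2$ and integrate, and compare the result with \eqref{eq:stable} for $\xi=(g-k)_+\zeta$. The terms containing $\nabla g$ cancel, and we obtain
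\begin{equation}\label{eq:tiltcacc}
 \int_MV(g-k)_+\zeta^2\leq C\int_{M\cap\{g>k\}}(1+H)\bigl(\zeta^2+|\nabla\zeta|^2\bigr).
\end{equation}

For $i\geq0$ put
\[
 k_i=(2-2^{-i})\tau,\qquad r_i=1+2^{-i},\qquad
 m_i=\int_{M\cap B_{r_i}\cap\{g>k_i\}}(1+H).
\]
Let $\zeta\in C_c^\infty(B_{r_i};[0,1])$ equal $1$ on $B_{r_{i+1}}$, with $|D\zeta|\leq C2^i$. Let $k'=(k_i+k_{i+1})/2$. By \eqref{eq:tiltcacc} with $k=k_i$,
\[
 \int_{M\cap\{g>k'\}}V\zeta^2\leq C8^im_i .
\]
Apply \eqref{eq:sobolev} to $\psi=\zeta\min\{1,(g-k')_+/(k_{i+1}-k')\}$. By the Cauchy--Schwarz inequality,
\[
 m_{i+1}^{1/\chi}\leq C2^i\Bigl(m_i+\int_{M\cap\{g>k'\}}\zeta\sqrt{HV}\Bigr)\leq C8^im_i .
\]
Since $\chi>1$, we get $m_i\to0$ when $m_0\leq\varepsilon_1(n)$. This proves the lemma.
\end{proof}

The next lemma finds the direction $e$. It is the place where embeddedness is used.

\begin{lemma}\label{lem:flat}
For every $\Theta>0$ there are $\varepsilon,\theta\in(0,1)$ with the following property. If $M\in\cS_0$, $|M|\leq\Theta$ and $\int_MH\leq\varepsilon$, then $g\leq1/2$ on $M\cap B_\theta$ for some unit vector $e$.
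\end{lemma}

\begin{proof}
Suppose that $M_j$ is a counterexample for $\varepsilon=\theta=1/j$. Then $\int_{M_j}|A|\to0$. After passing to a subsequence, the measures $(X,\nu)_\#\mu_j$ converge to a measure $W$ on $B_2\times\mathbb S^n$. We claim that if $(0,e)$ and $(0,e')$ lie in $\spt W$, then $e'=\pm e$.

Suppose not. Let $\Pi$ be the plane spanned by $e,e'$, write $X=(y,z)\in\Pi\times\Pi^\perp$, and let $D=\{z\in\Pi^\perp:|z|<1/2\}$. Fix $\sigma>0$, small in terms of the angle between the lines $\R e$ and $\R e'$. For $\nu$ near $e$ and $b\in\Pi^\perp$, put
\[
 \hat y=y+\frac{\langle z,\nu\rangle}{\langle e,\nu\rangle}e,\qquad
 \hat b=b-\frac{\langle b,\nu\rangle}{\langle e,\nu\rangle}e .
\]
Then $\hat b\perp\nu$. With $\nu$ held fixed, the derivatives of $z$ and $\hat y$ in the direction $\hat b$ are $b$ and $0$.

Let $\psi=\psi(\hat y,\nu)\geq0$ be smooth, supported in $\{|\hat y|<\sigma,\ |\nu-e|<\sigma\}$, and positive at $(0,e)$. Let $\rho_j$ be the restriction to $D$ of $z_\#(\psi\mu_j)$. For $\phi\in C_c^\infty(D)$, the divergence theorem for the tangent field $\phi(z)\psi\hat b$ gives
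\[
 \Bigl|\int_D\partial_b\phi\,d\rho_j\Bigr|\leq C|b|\sup|\phi|\int_{M_j}|A| .
\]
So $\rho_j$ is a $BV$ function whose total variation tends to zero. By the Poincar\'e inequality, a subsequence converges in $L^1(D)$ to a constant. This constant is positive because $(0,e)\in\spt W$.

Consequently, for all $z\in D$ outside a set of measure $o(1)$, the slice $M_j\cap(\Pi+z)$ contains a point with $|y|<2\sigma$ and $|\nu-e|<\sigma$. The same holds for $e'$. By Sard's theorem and the coarea formula, for large $j$ some slice contains both kinds of point, is a properly embedded $1$-manifold in $(\Pi+z)\cap B_2$, and has $\int|A|\,ds<\sigma$.

On the component through the first point we have $|\nu-e|<2\sigma$. So this component crosses the whole disc within distance $C\sigma$ of the line $\langle y,e\rangle=0$. The component through the second point has $|\nu-e'|<2\sigma$, and it follows the line $\langle y,e'\rangle=0$ in the same way. For small $\sigma$ the two components are distinct and must intersect. This contradiction proves the claim.

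Choose $e$ so that $(0,\nu)\in\spt W$ implies $\nu=\pm e$. Since $\spt W$ is closed, it misses the compact set $\overline B_{2s}\times\{g\geq\tau\}$ for some $s\in(0,1)$. Hence
\[
 \int_{M_j\cap B_{2s}\cap\{g>\tau\}}(1+H)\to0 .
\]
Lemma~\ref{lem:tilt}, applied to $s^{-1}M_j$, gives $g\leq2\tau\leq1/2$ on $M_j\cap B_s$ for large $j$. This contradicts the choice of $M_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Lemma~\ref{lem:flat}, applied to $r^{-1}M$, gives the first assertion. For the second we work on $M\cap B_{\theta r}$, at the original scale. There $\varphi=|\langle\nu,e\rangle|$ is smooth, $\varphi\geq1/2$, $|\nabla\varphi|\leq H$ and $|L\varphi+V\varphi|\leq\Lambda$. Put $h=H/\varphi$. By \eqref{eq:jacobi} with $\delta=0$,
\[
 \Div_M(\varphi^2F\nabla h)=\varphi LH-HL\varphi\geq\varphi\Delta_Mf-CH .
\]
Multiply by $h^{P-1}\zeta^2$, where $P\geq2$, and integrate by parts. The term containing $\Delta_Mf$ is at most
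\[
 C\int_M\bigl(Hh^{P-1}\zeta^2+P\sqrt H\,h^{P-2}|\nabla h|_F\,\zeta^2+h^{P-1}\zeta|\nabla\zeta|\bigr).
\]
Since $h\geq H\geq\sqrt{2/\Lambda}$, Young's inequality yields
\[
 \int_M|\nabla(h^{P/2}\zeta)|_F^2\leq CP^2\int_MHh^P\bigl(\zeta^2+|\nabla\zeta|^2\bigr).
\]
Combine this with \eqref{eq:sobolev2} and iterate over $P=2\chi^i$ on nested balls. This is Moser's iteration for the measure $H\,d\mu$. It gives
\[
 \sup_{M\cap B_{\theta r/2}}h\leq C\Bigl(\int_{M\cap B_{\theta r}}Hh^2\Bigr)^{1/2}.
\]
Since $|A|\leq H\leq h\leq2H$, the theorem follows.
\end{proof}

\section{Density estimates and proof of the compactness theorem}\label{sec:density}

Fix $p\in[2,2+4/\sqrt n)$ and $\gamma\in(0,1/5)$, and put
\begin{equation}\label{eq:d}
 d=n-3-p+(p+3)\gamma<n-4 .
\end{equation}
For $M_j\in\cS(U,\Lambda)$, define the measures
\[
 \cE_j=\bigl(H^{p-2}|\nabla H|_F^2+VH^p+H^{p+1}\bigr)\,\mu_j .
\]

\begin{proposition}\label{prop:density}
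Suppose that $\cE_j$ converges weakly to a Radon measure $\cE$ on $U$, and that
\begin{equation}\label{eq:density}
 \limsup_{r\to0}r^{-d}\cE(B_r(X_0))<\infty .
\end{equation}
Then the curvatures of the $M_j$ are uniformly bounded near $X_0$.
\end{proposition}

\begin{proof}
Take $X_0=0$. Fix $r_0<1$ so small that $\overline B_{r_0}\subset U$ and $2f|X|\leq H/4$ on every $M_j\cap B_{r_0}$. We have $\cE(\overline B_s)\leq Cs^d$ for $s\leq r_0$. The constants below do not depend on $j$ or on $r\in(0,r_0/2]$.

\medskip
\noindent\textbf{Step 1: the part where $H$ is large.}
Let $\varrho=(|X|^2+r^2)^{1/2}$ and $Y=\varrho^{2-n}FX^T$. Using \eqref{eq:basic}, $F\leq(H+\kappa_-)I$ and $V\geq H\kappa_-^2$, we find
\[
 \Div_MY\geq\varrho^{2-n}\bigl(H-(n-2)\kappa_--2f|X|\bigr)
 \geq\varrho^{2-n}\Bigl(\frac H2-\frac{n^2V}{H^2}\Bigr).
\]
Multiply by $w^2$, where $w$ is supported in $B_{r_0}$, and integrate by parts. Since $|\langle Y,\nabla w\rangle|\leq\varrho^{3-n}\sqrt{2H}|\nabla w|_F$, we obtain the Hardy inequality
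\begin{equation}\label{eq:hardy}
 \int_{M_j}\varrho^{2-n}Hw^2\leq C\int_{M_j}\Bigl(\varrho^{4-n}|\nabla w|_F^2+\varrho^{2-n}\frac V{H^2}w^2\Bigr).
\end{equation}

Let $K=r^{\gamma-1}$ and $w=\xi\min\{1,(2H/K-1)_+\}$, where $\xi\in C_c^\infty(B_{r_0})$ is a fixed cutoff equal to $1$ on $B_{r_0/2}$. Then
\[
 (|\nabla w|_F^2+Vw^2)\,\mu_j\leq CK^{-p}\cE_j ,
\]
and $H^{-2}\leq4r^{-2\gamma}\varrho^2$ on the support of $w$. So \eqref{eq:hardy} gives
\[
 r^{2-n}\int_{M_j\cap B_r\cap\{H>K\}}H\leq CK^{-p}r^{-2\gamma}\int_{B_{r_0}}\varrho^{4-n}\,d\cE_j .
\]
Since $d<n-4$, a sum over dyadic annuli shows that $\int_{\overline B_{r_0}}\varrho^{4-n}d\cE\leq Cr^{4-n+d}$. By \eqref{eq:d},
\[
 \limsup_{j\to\infty}\int_{M_j\cap B_r\cap\{H>K\}}H\leq Cr^{2+p+d-(p+2)\gamma}=Cr^{n-1+\gamma}.
\]
Put $\Theta(r)=\limsup_jr^{-n}|M_j\cap B_r|$. Adding the part where $H\leq K$, we get
\begin{equation}\label{eq:Hdecay}
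 \limsup_{j\to\infty}\int_{M_j\cap B_r}H\leq r^{n-1+\gamma}\bigl(\Theta(r)+C\bigr).
\end{equation}

\medskip
\noindent\textbf{Step 2: the area ratios.}
The first variation formula gives
\[
 \frac{d}{ds}\bigl(s^{-n}|M_j\cap B_s|\bigr)\geq-s^{-n}\int_{M_j\cap B_s}H
\]
in the sense of distributions. Integrate from $r$ to $r_0/2$, let $j\to\infty$, and use \eqref{eq:Hdecay}. This gives
\[
 \Theta(r)\leq C+\int_r^{r_0/2}s^{\gamma-1}\bigl(\Theta(s)+C\bigr)\,ds .
\]
By Gronwall's inequality, $\Theta(r)\leq C$.

In view of \eqref{eq:Hdecay}, the hypotheses of Theorem~\ref{thm:eps} now hold for one small $r$ and all large $j$. The integrals of $H^3$ are controlled by $\cE_j$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first reduce (b) to (a). Given $X_0\in U$, choose an open ball $B_R(a)$ that contains $\R^{n+1}\setminus U$ and whose closure omits $X_0$. Proposition~\ref{prop:weighted} applies to $\eta=|X-a|^2-R^2$. It bounds $\int H^3$ uniformly near $X_0$, so (a) holds.

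Now assume (a). We may take $\alpha\leq1$. By Proposition~\ref{prop:local}, the measures $\cE_j$ are locally uniformly bounded. Pass to a subsequence along which they converge for every rational $p\in[2,2+4/\sqrt n)$. Let $S$ be the set of points of $U$ that have no neighborhood in which the curvatures of the $M_j$ are uniformly bounded. This set is relatively closed.

By Proposition~\ref{prop:density}, \eqref{eq:density} fails at every point of $S$. If $d\leq0$, this forces $S=\emptyset$. If $d>0$, the Vitali covering lemma gives $\mathcal H^d(S)=0$. Finally, $d\to n-5-4/\sqrt n$ as $p\to2+4/\sqrt n$ and $\gamma\to0$, and this limit is negative for $n\leq6$.
\end{proof}

\section{Blow-up of graphs and proof of the existence theorem}\label{sec:exist}

In this section we work with graphs $t=u(x)$ over $\Omega\subset\R^{n+1}$. They are hypersurfaces of dimension $n+1$, oriented by the downward normal. We write $\kappa[u]$ for their principal curvatures.

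We use the following case of a theorem of Lin--Trudinger \cite{LT}; see also \cite{ILT}. Let $\partial\Omega$ be smooth and $2$-convex. Let $\Psi\in C^\infty(\overline\Omega\times\R)$ satisfy $\Psi>0$, $\Psi_t\geq0$, and $\Psi(x,0)\leq\sigma_2(\kappa[\partial\Omega])$ on $\partial\Omega$. If the equation in
\begin{equation}\label{eq:dirichlet}
 \sigma_2(\kappa[u])=\Psi(x,u),\quad\kappa[u]\in\Gamma_2\quad\text{in }\Omega,
 \qquad u=0\quad\text{on }\partial\Omega
\end{equation}
has a bounded admissible subsolution, then \eqref{eq:dirichlet} has a solution in $C^\infty(\overline\Omega)$.

Assume the hypotheses of Theorem~\ref{thm:exist}. Choose smooth functions $f_j$ that converge uniformly to $f$ and have bounded gradients. Choose $0\leq b_j\in C_c^\infty(\Omega\cap\Omega_0)$ with $b_j\geq(n+1)^2j^2$ at all points whose distance from the complement of $\Omega\cap\Omega_0$ is at least $1/j$. Put
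\[
 \Psi_j(x,t)=\vartheta_j(t)\bigl(f_j(x)+b_j(x)\bigr).
\]
Here $\vartheta_j$ is smooth and nondecreasing, equals $1$ for $t\geq-j$, and equals a small positive constant for $t\leq-j-1$. If this constant is small enough, a lower spherical cap over $\overline\Omega$ placed below $t=-j-1$ is a subsolution. So for large $j$ there is a solution $u_j$ of \eqref{eq:dirichlet} with $\Psi=\Psi_j$.

\begin{lemma}[Barriers]\label{lem:barrier}
Every point of $\partial\Omega_0\cap\Omega$ has a neighborhood on which $u_j\leq-j+C$ for large $j$. Every point of $\partial\Omega\setminus\overline\Omega_0$ has a neighborhood in $\overline\Omega$ on which $u_j\geq-C$ for large $j$. The neighborhoods and constants do not depend on $j$.
\end{lemma}

\begin{proof}
First let $x$ have distance at least $2/j$ from the complement of $\Omega\cap\Omega_0$. The function $u_j(y)+(j^{-2}-|y-x|^2)^{1/2}$ attains its maximum over $\overline B_{1/j}(x)$ at an interior point $y$. There all $\kappa_i[u_j]\leq j$, so $\Psi_j(y,u_j(y))<b_j(y)$. Hence $u_j(x)\leq u_j(y)<-j$. Thus $u_j<-j$ on each compact subset of $\Omega\cap\Omega_0$ for large $j$.

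Next, let $\Phi$ be smooth with $D\Phi\neq0$ on a compact set, and let $v=\text{const}\pm K/\Phi$ on the part where $\Phi>0$. As $K\to\infty$, $\kappa[v]$ converges uniformly to $(\kappa^\Phi,0)$, where $\kappa^\Phi$ denotes the curvatures of the level sets of $\Phi$ with respect to $Dv/|Dv|$. Indeed, $|Dv|\geq cK/\Phi^2$, and the term $\pm2K\Phi^{-3}D\Phi\otimes D\Phi$ of $D^2v$ contributes only $O(\Phi^3/K^2)$ to the shape operator.

Let $a\in\partial\Omega_0\cap\Omega$, and let $d_0$ be the signed distance to $\partial\Omega_0$, positive outside $\Omega_0$. For small $r$ and $\epsilon$, put
\[
 \Phi=-d_0+\epsilon(r^2-|x-a|^2),\qquad
 O=\{x\in B_{2r}(a):\Phi>0,\ d_0>-\epsilon r^2\}.
\]
Then $a\in O\Subset B_{2r}(a)\Subset\Omega$. Let $v=-j+K/\Phi$. Because $f>0$, hypothesis (ii) is an open condition. So for large $K$ and $j$, there is no point of $O$ at which $\kappa[v]\in\Gamma_2$ and $\sigma_2(\kappa[v])\geq f_j$.

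On $\partial O$, either $v=+\infty$ or $u_j<-j$. At a positive interior maximum of $u_j-v$ we would have $u_j>-j$, and therefore $\kappa[v]\in\Gamma_2$ and $\sigma_2(\kappa[v])\geq\sigma_2(\kappa[u_j])\geq f_j$. Hence $u_j\leq v$ in $O$, which proves the first assertion.

Finally, let $a\in\partial\Omega\setminus\overline\Omega_0$, and let $d_1$ be the signed distance to $\partial\Omega$, positive outside $\Omega$. Put
\[
 \Phi=d_1+\epsilon(r^2-|x-a|^2),\qquad O=\Omega\cap\{\Phi>0\},\qquad v=-K/\Phi .
\]
For small $r,\epsilon$ and large $K,j$, the set $O$ misses $\Omega_0$, and (i) gives $\kappa[v]\in\Gamma_2$ and $\sigma_2(\kappa[v])>f_j\geq\Psi_j$ in $O$. So $v-u_j$ has no interior maximum in $O$. It is negative near $\partial O$, and hence $u_j\geq v$ in $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Put $\Omega'=\Omega\setminus\overline\Omega_0$.

\medskip
\noindent\textbf{Step 1: choice of height.}
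The interval $(-3j/4,-j/4)$ contains at least $c\sqrt j$ disjoint intervals of length $2\sqrt j$. One of them, with center $t_j$, therefore satisfies
\begin{equation}\label{eq:window}
 \bigl|\{x\in\Omega:|u_j(x)-t_j|<\sqrt j\}\bigr|\to0 .
\end{equation}
Let $M_j$ be the part of the graph of $u_j-t_j$ that lies in $\Omega'\times(-\sqrt j,\sqrt j)$. By Lemma~\ref{lem:barrier}, each point of $\partial\Omega'\setminus\Sigma$ has a neighborhood over which $M_j$ is empty for large $j$.

On $M_j$ we have $\sigma_2=f_j(x)$. Let $E_t$ be the upward unit vector and $\varphi=-\langle\nu,E_t\rangle>0$. Since $f_j$ does not depend on $t$, \eqref{eq:basic} gives $|L\varphi+V\varphi|\leq|Df_j|\varphi$. Multiplying by $\xi^2/\varphi$ and integrating by parts gives \eqref{eq:stable}. Thus there is a fixed $\Lambda$ such that $M_j\in\cS(\Omega'\times(-\sqrt j,\sqrt j),\Lambda)$ for all large $j$.

\medskip
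\noindent\textbf{Step 2: integral bounds.}
Extend $\nu$ to $\Omega\times\R$ independently of $t$. Its divergence is $H>0$. Hence every bounded piecewise smooth region $O$ below the graph $\mathcal G_j$ of $u_j-t_j$ satisfies
\begin{equation}\label{eq:calib}
 |\partial O\cap\mathcal G_j|\leq|\partial O\setminus\mathcal G_j| .
\end{equation}
In particular, $|M_j\cap\{|t|<T\}|\leq C(1+T)$.

Let $(x_0,t_0)\in\Omega'\times\R$. By (iii), $x_0$ is not in the convex hull of $\Sigma$. Choose an open ball $B_R(a)\supset\Sigma$ whose closure omits $x_0$, and set
\[
 \eta=|x-a|^2-R^2-\tfrac14(t-t_0)^2 .
\]
By Step 1, $M_j\cap\{\eta\geq0\}$ is compact for large $j$. Here $\tr F=nH$ and $F\leq2HI$, so
\[
 \sum_i\ell_iD^2\eta(e_i,e_i)\geq2nH-5H\geq H .
\]
Proposition~\ref{prop:weighted} bounds $\int H^3$ uniformly near $(x_0,t_0)$.

We can now apply Theorem~\ref{thm:main}(a), in dimension $n+1$, on $U=\Omega'\times(-1,1)$. Along a subsequence, the curvatures are locally bounded outside a relatively closed set $\widetilde S\subset U$ with
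\begin{equation}\label{eq:Stilde}
 \dim_{\mathcal H}\widetilde S\leq n-4-\frac4{\sqrt{n+1}} .
\end{equation}

\medskip
\noindent\textbf{Step 3: the limit set.}
The characteristic functions of the epigraphs of $u_j-t_j$ are bounded in $BV(U)$. By \eqref{eq:window}, their $t$-derivatives tend to zero in total variation. So a subsequence converges in $L^1$ to the characteristic function of a set $E'\times(-1,1)$.

Let $E$ be the union of $\Omega\cap\overline\Omega_0$ and the set of points of $\Omega'$ near which $E'$ has full measure. By Lemma~\ref{lem:barrier}, $E$ is open and misses a neighborhood of $\partial\Omega\setminus\overline\Omega_0$. It follows that $M=\partial E\cap\Omega$ is a nonempty subset of $\Omega'$, that $\overline E\cap\partial\Omega\subset\overline\Omega_0$, and that $\overline M\setminus M\subset\Sigma$.

\medskip
\noindent\textbf{Step 4: multiplicity one.}
Let $x\in M$ and $X=(x,t)\in U\setminus\widetilde S$. Near $X$, each $M_j$ consists of a bounded number of disjoint sheets with bounded curvature. On these sheets the equation is uniformly elliptic and concave, with Lipschitz right-hand side. By the Evans--Krylov and Schauder estimates \cite{CC}, a subsequence of the sheets converges in $C^2$. At least one limit sheet contains $X$. All limit sheets through $X$ are tangent there, since they are limits of disjoint sheets.

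Suppose that two or more sheets converge to sheets through $X$. Write two consecutive ones as graphs over the common tangent plane, with limits $w_-\leq w_+$. After passing to a subsequence, there are two cases.

If the region between them lies in the epigraph, then $\nu$ points out of that region. So $H>0$ gives $\Delta w_+<0<\Delta w_-$ at $X$. This is impossible at a minimum of $w_+-w_-$.

If the region lies below the graph, apply \eqref{eq:calib} to its part over a ball $B_s$ of the tangent plane centered at $X$. Since $w_+-w_-\leq Cs^2$ there, we get $2|B_s|\leq Cs^{n+2}$ in the limit. This fails for small $s$, because $B_s$ has dimension $n+1$.

So there is exactly one sheet, and it bounds $E\times(-1,1)$ near $X$. Hence $M$ is a $C^2$ hypersurface near $x$. The cylinder over it has principal curvatures $(\kappa,0)$, so $M$ satisfies \eqref{eq:main} near $x$. If $f$ is smooth, so is $M$ near $x$, by Schauder theory.

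\medskip
\noindent\textbf{Step 5: the singular set.}
Let $S=\{x\in M:\{x\}\times(-1,1)\subset\widetilde S\}$. This set is relatively closed in $M$, and $M\setminus S$ is regular by Step 4. If $S\neq\emptyset$, then
\[
 \dim_{\mathcal H}S+1\leq\dim_{\mathcal H}\bigl(S\times(-1,1)\bigr)\leq\dim_{\mathcal H}\widetilde S .
\]
With \eqref{eq:Stilde}, this gives $\dim_{\mathcal H}S\leq n-5-4/\sqrt{n+1}$. The right side is negative for $n\leq6$, so $S$ is empty in those dimensions.
\end{proof}

\end{document}
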